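\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}

\title{Hilbert's fourth problem on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert's fourth problem, projective metrics, geodesic rigidity, negative curvature}

\begin{abstract}
We consider the continuous metrics on a closed Riemannian manifold for which the Riemannian geodesics are locally shortest paths. If the manifold is real analytic, negatively curved, and of dimension at least three, we prove that every such length metric is a constant multiple of the Riemannian distance. The competing metric is not assumed to be Finsler or to have any differentiability. Asymmetric solutions differ from these only by a closed one-form. The corresponding statements are false for surfaces and for flat tori.
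\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold with distance function $d_g$. We call a metric $d$ on $M$ \emph{projective} if it induces the topology of $M$ and there is some $\delta>0$ such that
\begin{align*}
d(x,z)=d(x,y)+d(y,z)
\end{align*}
whenever $y$ lies on a $g$-geodesic segment from $x$ to $z$ of length less than $\delta$.

When the geodesics are the straight lines in a convex set, describing the projective metrics is Hilbert's fourth problem. There the solutions are plentiful, as the work of Hamel~\cite{Ham}, Busemann~\cite{Bus}, and Pogorelov~\cite{Pog} shows. The problem of describing them for other systems of geodesics is listed in Papadopoulos' survey~\cite{Pap}, and \'Alvarez Paiva and Barbosa Gomes~\cite{AB} pose it for compact flat manifolds. We solve it for closed analytic manifolds of negative curvature in dimension at least three:

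\begin{theorem}\label{thm:main}
Suppose $(M,g)$ is a closed connected real analytic Riemannian manifold of dimension $n\geq 3$ with negative sectional curvature. If $d$ is a projective metric on $M$, then there exists $c>0$ such that $d=c\,d_g$ near the diagonal. In particular, if $d$ is a length metric then $d=c\,d_g$.
\end{theorem}

Three examples explain the hypotheses. First, suppose $M$ is a surface and $g'$ is a second negatively curved metric. The geodesics of $g$ and $g'$ in the universal cover are identified by their endpoints. Declare the distance from $x$ to $y$ to be the Liouville measure, for $g'$, of the set of $g$-geodesics crossing $[x,y]$. This gives a projective metric which, after normalization, has the marked length spectrum of $g'$ (compare~\cite{Ota}). So the theorem fails in dimension two.

Second, if $u:\Rb\to\Rb$ is an increasing homeomorphism commuting with integer translations, then
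\begin{align*}
d(x,y)=\abs{x-y}+\abs{u(x_1)-u(y_1)}
\end{align*}
descends to a projective metric on the flat torus of any dimension. This construction is due to Busemann, see~\cite{AB}.

Third, if $M$ contains a closed totally geodesic hypersurface, we can add to $d_g$ the number of times a segment crosses it, counting endpoints with weight $1/2$. The result has the same geodesics as $g$ but is discontinuous.

Symmetry and positivity play no role in the proof. By a \emph{weak projective metric} we mean a continuous real valued function $d$ on $\{(x,y): d_g(x,y)<\delta\}$, for some $\delta$ smaller than the injectivity radius, such that
\begin{align*}
d(x,z)\leq d(x,y)+d(y,z)
\end{align*}
whenever all terms are defined, with equality when $y$ lies on the minimizing geodesic from $x$ to $z$. The general statement is:

\begin{theorem}\label{thm:weak}
Suppose $(M,g)$ is as in Theorem~\ref{thm:main} and $d$ is a weak projective metric. Then there exist $c\geq 0$ and a continuous function $h$ on the universal cover $\wt M$ such that the lift of $d$ satisfies
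\begin{align*}
d(x,y)=c\,d_g(x,y)+h(y)-h(x)
\end{align*}
for all $x,y\in\wt M$ with $d_g(x,y)<\delta$.
\end{theorem}

To prove this we differentiate $d$ in the sense of distributions. The triangle inequality makes the fiberwise Hessian of the resulting length density a non-negative matrix of measures, and its trace $\mu$ is a measure on the unit tangent bundle $SM$ invariant under the geodesic flow. Theorem~\ref{thm:weak} amounts to showing that $\mu$ is a multiple of the Liouville measure. Since the flow is ergodic, the whole difficulty lies in the singular part of $\mu$.

The singular part can only live on geodesics along which the curvature tensor $R$ has a special form. Let $R_v=R(\cdot,v)v$ be the Jacobi operator. Given an orthonormal pair $(v,e)$, let $E=\{v,e\}^\perp$ and define $B:E\to E$ by
\begin{align*}
\ip{Bw,w'}=\ip{R(e,w)v,w'}.
\end{align*}

\begin{definition}\label{def:adm}
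The pair $(v,e)$ is \emph{admissible} if
\begin{enumerate}
\item $\ip{R(a,b)v,e}=0$ for all $a,b\in e^\perp$, and
\item $B$ is symmetric and commutes with $R_v|_E$.
\end{enumerate}
A unit speed geodesic $\gamma$ is \emph{exceptional} if there is a parallel field $e(t)$ along $\gamma$ with $(\dot\gamma(t),e(t))$ admissible for all $t$. Let $K\subset SM$ be the set of vectors tangent to exceptional geodesics.
\end{definition}

Taking $b=v$ in (1) shows that $e$ is an eigenvector of $R_v$. So $R_v$ preserves $E$ and (2) makes sense. For instance, every geodesic in a complete totally geodesic hypersurface is exceptional.

\begin{proposition}\label{prop:measure}
Suppose $(M,g)$ is a closed smooth Riemannian manifold, $d$ is a weak projective metric, and $\mu$ is the associated measure. Then:
\begin{enumerate}
\item $\mu(N)=0$ for every submanifold $N\subset SM$ of codimension at least two which is tangent to the geodesic flow,
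\item the singular part of $\mu$ is concentrated on $K$.
\end{enumerate}
\end{proposition}

The first part is where the continuity of $d$ is used. The next result, which concerns $g$ alone, shows that the two parts together leave no room for a singular part unless the curvature is constant.

\begin{theorem}\label{thm:exceptional}
Suppose $(M,g)$ is as in Theorem~\ref{thm:main}. Then either $g$ has constant curvature, or $K$ is a finite union of flow invariant submanifolds of codimension at least two in $SM$.
\end{theorem}

In constant curvature every geodesic is exceptional, and we use Ratner's measure classification theorem instead.

\begin{remark}
Analyticity of $g$ is used only in Theorem~\ref{thm:exceptional}. So Theorems~\ref{thm:main} and~\ref{thm:weak} also hold for every smooth negatively curved $g$ with no exceptional geodesic. We do not prove them for all smooth negatively curved metrics.
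\end{remark}

\subsection{Differentiable metrics}
Matveev and Topalov~\cite{MT} proved that a Riemannian metric with ergodic geodesic flow is determined up to scale, among Riemannian metrics, by its unparametrized geodesics. Matveev~\cite{Mat} proved geodesic rigidity for all Riemannian metrics on a closed hyperbolic manifold. Lang~\cite{Lan} treated real analytic Finsler metrics on surfaces of negative Euler characteristic, and \'Alvarez Paiva and Barbosa Gomes~\cite{AB} treated $C^2$ Finsler metrics on compact flat manifolds and on compact symmetric spaces of higher rank.

When $d$ comes from a smooth Finsler metric, the density of $\mu$ is a known first integral (see Bucataru~\cite{Buc}), and Theorem~\ref{thm:weak} follows quickly from ergodicity. That argument also works on surfaces, so by the first example above it cannot extend to continuous metrics. We know of no earlier rigidity theorem in variable negative curvature without a differentiability hypothesis on $d$.

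\subsection{Other sources of the argument}
For smooth Lagrangians the differential equations in Section~\ref{sec:hessian} are due to Hamel~\cite{Ham} and Rapcs\'ak~\cite{Rap}. Extracting algebraic conditions from such equations is the method of Douglas~\cite{Dou}. To apply these conditions to the singular part we use the extension by De Philippis and Rindler~\cite{DR} of Alberti's rank one theorem~\cite{Alb}.

Filip, Fisher, and Lowe~\cite{FFL} proved that a closed analytic manifold of non-constant negative curvature has only finitely many closed totally geodesic hypersurfaces. From their paper we take the idea of playing invariant analytic sets against the Anosov property, and Lemma~\ref{lem:nohyp} is essentially theirs. They conclude using the frame flow, while we use a convexity argument along geodesics.

\section{Notation}

Throughout, $(M,g)$ is closed, connected, and of dimension $n\geq3$. Let $\dot TM$ be the tangent bundle minus the zero section and let $\varphi_t$ be the geodesic flow. We use the convention $R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}$. So Jacobi fields satisfy $J''+R_vJ=0$.

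Tensors on $\dot TM$ are sections of tensor powers of the pullback of $TM$, with components taken in an orthonormal basis $e_1,\dots,e_n$. We write $\partial_i$ for the derivative along the fiber and $D_i$ for the covariant derivative along the horizontal lift of $e_i$. Then $X=\sum v^iD_i$ generates the geodesic flow, and
\begin{align}\label{eq:comm}
\partial_i\partial_j=\partial_j\partial_i,\qquad \partial_iD_j=D_j\partial_i,\qquad \partial_jX=X\partial_j+D_j.
\end{align}
For a tensor $\alpha$ with one index, the Ricci identity reads
\begin{align}\label{eq:ricci}
D_kD_i\alpha_j-D_iD_k\alpha_j=-\ip{R(e_k,e_i)v,\partial\alpha_j}-\ip{\alpha,R(e_k,e_i)e_j}.
\end{align}

Distributions are viewed as generalized functions, using the Sasaki volume on $\dot TM$ and the Liouville measure $m$ on $SM$. Differential operators, and pullbacks by smooth families of local diffeomorphisms, act continuously on distributions. So linear identities built from these operations extend from smooth functions to distributions.

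When the curvature is negative, the geodesic flow on $SM$ is Anosov and $m$ is ergodic~\cite{Ano}.

\section{The Hessian of a projective metric}\label{sec:hessian}

Fix a weak projective metric $d$. For $v\in TM$, cut the geodesic $\exp(tv)$, $0\leq t\leq1$, into pieces of length less than $\delta$, and let $\ell(v)$ be the sum of the values of $d$ on the consecutive pairs of endpoints. This does not depend on the subdivision, and $\ell$ is continuous.

\subsection{The length density}

\begin{lemma}\label{lem:F}
There is a distribution $F$ on $\dot TM$, positively homogeneous of degree one, such that
\begin{align}\label{eq:F}
\ell(tv)=\int_0^tF(\varphi_sv)\,ds
\end{align}
for all $t\geq0$. Moreover, on $SM$ we have $F=f_1+Xf_2$ for some continuous functions $f_1,f_2$.
\end{lemma}

\begin{proof}
On $SM$ the functions $\ell_t(v)=\ell(tv)$ satisfy $\ell_{s+t}=\ell_s+\ell_t\circ\varphi_s$. Let $f_1=\ell_1$ and $f_2=-\int_0^1\ell_s\,ds$. Then
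\begin{align*}
\int_0^tf_1\circ\varphi_s\,ds=\int_0^t(\ell_{s+1}-\ell_s)\,ds,\qquad
f_2\circ\varphi_t-f_2=\ell_t-\int_0^1(\ell_{t+s}-\ell_s)\,ds.
\end{align*}
The two integrals on the right are equal. So $F=f_1+Xf_2$ satisfies~\eqref{eq:F} on $SM$. Extend $F$ by homogeneity.
\end{proof}

\subsection{Convexity and Hamel's equations}

Let $S_{ij}=\partial_i\partial_jF$. By homogeneity $Sv=0$.

\begin{proposition}\label{prop:hamel}
With the notation above:
\begin{enumerate}
\item $S$ is a positive semidefinite matrix of measures,
\item $D_i\partial_jF=D_j\partial_iF$ and $XS=0$,
\item $\partial_kS_{ij}$ and $D_kS_{ij}$ are symmetric in all three indices.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on a relatively compact open subset of $\dot TM$. Let $w$ be a smooth vector field on $M$. For $v\in T_xM$ with geodesic $\gamma$, and small $t>0$ and $s\in\Rb$, let $\sigma_{t,s}:[-t,t]\to M$ be the broken geodesic with values $\gamma(-t)$, $\exp_x(sw(x))$, $\gamma(t)$ at the times $-t$, $0$, $t$. Define
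\begin{align*}
\Theta_{t,s}(v)=\ell\big(t\dot\sigma_{t,s}(-t)\big)+\ell\big(t\dot\sigma_{t,s}(0^+)\big)-\ell\big(2t\dot\gamma(-t)\big).
\end{align*}
Then $\Theta_{t,s}\geq0$ by the triangle inequality, and $\Theta_{t,0}=0$.

For fixed small $s$, the maps $v\mapsto\dot\sigma_{t,st}(-t)$ and $v\mapsto\dot\sigma_{t,st}(0^+)$ extend smoothly to $t=0$, where they equal $v+sw$ and $v-sw$. By~\eqref{eq:F}, $t^{-1}\ell(t\,\cdot)\to F$ as $t\to0$. So
\begin{align*}
0\leq\lim_{t\to0}t^{-1}\Theta_{t,st}=F(v+sw)+F(v-sw)-2F(v).
\end{align*}
Dividing by $s^2$ and letting $s\to0$ gives $\ip{Sw,w}\geq0$. This proves (1).

Now fix $t$. By~\eqref{eq:F},
\begin{align*}
\Theta_{t,s}=\int_{-t}^t\big(F(\dot\sigma_{t,s}(r))-F(\varphi_rv)\big)\,dr,
\end{align*}
and for small $s$ the maps $v\mapsto\dot\sigma_{t,s}(r)$ are local diffeomorphisms. So the pairing of $\Theta_{t,s}$ with a non-negative test function is a smooth function of $s$ with a minimum at $0$. The first variation formula then gives
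\begin{align*}
\int_{-t}^t\ip{J(r),(DF-X\partial F)(\varphi_rv)}\,dr=0,
\end{align*}
where $J$ is the broken Jacobi field with $J(\pm t)=0$ and $J(0)=w$. Dividing by $t$ and letting $t\to0$, we obtain $X\partial_iF=D_iF$. Applying $\partial_j$ and using~\eqref{eq:comm},
\begin{align*}
XS_{ij}=D_i\partial_jF-D_j\partial_iF.
\end{align*}
The left side is symmetric and the right side is antisymmetric, so both vanish. This is (2). Finally, (3) follows from (2) and~\eqref{eq:comm}, since $D_kS_{ij}=\partial_jD_k\partial_iF$.
\end{proof}

\begin{definition}
The \emph{measure associated to} $d$ is the restriction $\mu$ of $\tr S$ to $SM$.
\end{definition}

If $\Delta$ is the Laplacian along the fibers of $SM$, then by homogeneity
\begin{align}\label{eq:mu}
\mu=(\Delta+n-1)F.
\end{align}
On $SM$ we write $S=\Sigma\mu$, where $\Sigma$ is a Borel field of positive semidefinite matrices of trace one. Since $XS=0$, the measure $\mu$ is flow invariant, and for each $t$ the matrix $\Sigma(\varphi_tv)$ is the parallel transport of $\Sigma(v)$ for $\mu$-almost every $v$. The singular part $\mu_s$ of $\mu$ with respect to $m$ is also invariant.

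\subsection{Curvature identities}

\begin{lemma}\label{lem:curv}
For all vectors $a,b,c$,
\begin{align}\label{eq:H1}
\ip{SR(a,b)v,c}+\ip{SR(b,c)v,a}+\ip{SR(c,a)v,b}=0.
\end{align}
Moreover, if $Q=R_v$ or $Q=R_v^2$, then
\begin{align}\label{eq:H2}
[\partial_kQ,S]_{ij}+[\partial_iQ,S]_{jk}+[\partial_jQ,S]_{ki}=0.
\end{align}
\end{lemma}

\begin{proof}
Apply~\eqref{eq:ricci} to $\alpha=\partial F$ and sum cyclically over $k,i,j$. The left side vanishes because $D_i\alpha_j$ is symmetric, and the last term vanishes by the Bianchi identity. What remains is~\eqref{eq:H1}.

Taking $c=v$ in~\eqref{eq:H1} shows that $SR_v$ is symmetric. So $[Q,S]=0$, and hence
\begin{align*}
[\partial_kQ,S]_{ij}=-[Q,\partial_kS]_{ij}=\sum_l\big(Q_{jl}\,\partial_kS_{li}-Q_{il}\,\partial_kS_{lj}\big).
\end{align*}
Since $\partial S$ is totally symmetric, the cyclic sum of the right side is zero.
\end{proof}

\section{Proof of Proposition~\ref{prop:measure}}

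We first prove part (1). Near a point of $N$ choose coordinates $(y,r)$, with $r\in\Rb^k$ and $k\geq2$, in which $N=\{r=0\}$. Let
\begin{align*}
\psi_\epsilon(y,r)=\psi(y)\chi(r/\epsilon),
\end{align*}
where $\psi,\chi$ are non-negative test functions and $\chi(0)=1$. Write $L=\Delta+n-1$. By~\eqref{eq:mu} and Lemma~\ref{lem:F},
\begin{align}\label{eq:test}
\int\psi_\epsilon\,d\mu=\int f_1\,L\psi_\epsilon\,dm-\int f_2\,XL\psi_\epsilon\,dm.
\end{align}
We have $L\psi_\epsilon=O(\epsilon^{-2})$. Since $X$ is tangent to $N$, its $r$-components are $O(\epsilon)$ on the support of $\psi_\epsilon$, and so $XL\psi_\epsilon=O(\epsilon^{-2})$ as well. The support has volume $O(\epsilon^k)$. Thus both families are bounded in $L^1(m)$.

Both families also tend to zero as distributions, because $\psi_\epsilon\to0$ in $L^1(m)$. Since $f_1$ and $f_2$ are continuous, the right side of~\eqref{eq:test} tends to zero. The left side tends to $\int_N\psi\,d\mu$. So $\mu(N)=0$.

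For part (2) we need the following theorem.

\begin{theorem}\cite[Theorem 1.1]{DR}\label{thm:DR}
Suppose $\omega$ is a vector valued Radon measure on an open subset of $\Rb^d$ and $\sum_jA_j\partial_j\omega=0$ for some constant matrices $A_j$. Then at almost every point $x$, with respect to the singular part of $\abs\omega$, there exists $\xi\neq0$ such that
\begin{align*}
\Big(\sum_j\xi_jA_j\Big)\frac{d\omega}{d\abs\omega}(x)=0.
\end{align*}
\end{theorem}

\begin{lemma}\label{lem:rankone}
For $\mu_s$-almost every $v$ we have $\Sigma(v)=e\otimes e$ for some unit vector $e\perp v$.
\end{lemma}

\begin{proof}
Let $\theta^i$ and $\eta^i$ be the horizontal and vertical coframes on $\dot TM$. By Proposition~\ref{prop:hamel}(2),
\begin{align*}
\omega:=d\Big(\sum_i\partial_iF\,\theta^i\Big)=\sum_{i,j}S_{ij}\,\eta^j\wedge\theta^i.
\end{align*}
This is a closed two-form with measure coefficients. Apply Theorem~\ref{thm:DR} in local coordinates to the equation $d\omega=0$. At almost every singular point the density of $\omega$ is killed by the wedge product with a non-zero covector, and so has rank at most two. This rank is twice the rank of $\Sigma$. By homogeneity we conclude that $\Sigma$ has rank one $\mu_s$-almost everywhere on $SM$. The lemma follows since $\tr\Sigma=1$ and $\Sigma v=0$.
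\end{proof}

The identities~\eqref{eq:H1} and~\eqref{eq:H2} contain no derivative of $S$. So they hold with $e\otimes e$ in place of $S$ at $\mu_s$-almost every point. Taking $c=e$ and $a,b\perp e$ in~\eqref{eq:H1} gives condition (1) of Definition~\ref{def:adm}. In particular $R_ve=\kappa e$ for some $\kappa$.

For $w,w'\in E$, condition (1) gives $\ip{R(e,v)w,w'}=-\ip{R(w,w')v,e}=0$. Hence
\begin{align}\label{eq:B}
\ip{(\partial_wR_v)e,w'}=\ip{R(e,w)v+R(e,v)w,w'}=\ip{Bw,w'}.
\end{align}
Evaluating~\eqref{eq:H2} on $w'$, $e$, $w$ shows that $\ip{(\partial_wQ)e,w'}$ is symmetric in $w,w'\in E$. For $Q=R_v$ this says that $B$ is symmetric. For $Q=R_v^2$ it says that $(\kappa+R_v)B$ is symmetric on $E$, and so $B$ commutes with $R_v|_E$.

Thus $(v,e)$ is admissible for $\mu_s$-almost every $v$. By the invariance of $\mu_s$ and $\Sigma$, for almost every $v$ the parallel transport of this pair is admissible at all rational times, and hence at all times. So $\mu_s$ is concentrated on $K$. \qed

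\section{Proof of Theorem~\ref{thm:exceptional}}

In this section $g$ is real analytic and its sectional curvature is at most $-k_0<0$. We use the following standard facts about a compact real analytic manifold.
\begin{enumerate}
\item[(a)] Its ring of real analytic functions is Noetherian~\cite{Fri}.
\item[(b)] Analytic vector fields span each of its tangent spaces. This follows from the embedding theorem~\cite{Gra}.
\item[(c)] The zero set of an analytic function is a finite union of submanifolds, and its image under an analytic map is a compact subanalytic set~\cite{BM}.
\item[(d)] If $A$ is a compact subanalytic set of dimension $k$, then the points near which $A$ is not a $k$-dimensional analytic submanifold form a compact subanalytic set of smaller dimension~\cite[Section 7]{BM}.
\end{enumerate}

Let $P$ be the bundle of orthonormal pairs $(v,e)$ and let $\pi:P\to SM$ be the map $(v,e)\mapsto v$. Parallel transport lifts $\varphi_t$ to an analytic flow $\Phi_t$ on $P$. Let $\Zc\subset P$ be the set of pairs whose whole orbit is admissible. Admissibility is an analytic condition, so by (a) the set $\Zc$ is the zero set of an analytic function. Then $K=\pi(\Zc)$ is compact, subanalytic, and flow invariant.

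\subsection{The case $K\neq SM$}

\begin{lemma}\label{lem:nohyp}
A closed flow invariant subset of $SM$ which contains a smooth hypersurface is all of $SM$.
\end{lemma}

\begin{proof}
Let $N$ be the hypersurface and fix $v\in N$. The hyperplane $T_vN$ cannot contain both the weak stable and the weak unstable subspace. After possibly reversing time, $N$ is transverse to the weak stable leaf of $v$. So $N$ meets the weak stable leaf of every point near $v$. By ergodicity one of these points has a dense forward orbit, and then so does some point of $N$.
\end{proof}

If $K\neq SM$, the lemma shows that $K$ has codimension at least two. The set of points removed from $K$ in (d) is flow invariant, since each $\varphi_t$ is an analytic diffeomorphism. Applying (d) repeatedly, we write $K$ as a finite union of invariant submanifolds of codimension at least two.

\subsection{The case $K=SM$}

We show that in this case $g$ has constant curvature.

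Lift the normalized Liouville measure to a probability measure on $\Zc$, average it along the flow, and take a weak limit. This gives a $\Phi_t$-invariant probability measure $\nu$ on $\Zc$ which projects to the normalized Liouville measure. Let $\Ic$ be the ideal of analytic functions on $P$ which vanish on $\supp\nu$, and let $Y$ be its zero set. Then $Y\subset\Zc$ and $\pi(Y)=SM$. For $p\in Y$ define
\begin{align*}
T_p=\bigcap_{f\in\Ic}\ker d_pf.
\end{align*}
By (a) this depends measurably on $p$. Since $\Ic$ is invariant under the flow, $d\Phi_t(T_p)=T_{\Phi_tp}$ and $T_p$ contains the flow direction.

Call $p\in Y$ \emph{regular} if $d\pi$ maps $T_p$ onto the tangent space of $SM$. This condition is flow invariant. By (c), $Y$ is a finite union of submanifolds, and their tangent spaces lie in the spaces $T_p$. Applying Sard's theorem to each of them, we see that $\nu$-almost every point is regular.

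We write a tangent vector to $P$ at $p=(v,e)$ as $(\xi,\eta,\zeta)$, where $\xi$ is the velocity of the base point and $\eta,\zeta$ are the covariant derivatives of $v,e$. Thus
\begin{align*}
\eta\perp v,\qquad \zeta=\zeta_E-\ip{\eta,e}v\quad\text{with }\zeta_E\in E.
\end{align*}
Let $W=\{\zeta\in E:(0,0,\zeta)\in T_p\}$, and let $\Pi$ be the orthogonal projection of $E$ onto the complement of $W$. If $p$ is regular, there are unique linear maps $A,C:v^\perp\to\Pi E$ such that, for $\xi,\eta\in v^\perp$,
\begin{align}\label{eq:graph}
(\xi,\eta,\zeta)\in T_p\quad\Longleftrightarrow\quad\Pi\zeta_E=A\xi+C\eta.
\end{align}
Write $R_ve=\kappa e$, and let $b$ be the component of $R(v,e)e$ in $E$.

\begin{lemma}\label{lem:constraint}
At a regular point, $R_v-\kappa$ vanishes on $W$, and
\begin{align*}
B=(\kappa-R_v)\,C|_E,\qquad b=(R_v-\kappa)\,Ce.
\end{align*}
\end{lemma}

\begin{proof}
The vector $R_ve-\ip{R_ve,e}e$ vanishes on $\Zc$. So its inner product with any analytic vector field on $M$ belongs to $\Ic$. By (b), its derivative in any direction $(0,\eta,\zeta)\in T_p$ is zero. This means that
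\begin{align*}
R_v\zeta+R(e,\eta)v+R(e,v)\eta-\kappa\zeta\in\Rb e.
\end{align*}
Take the component in $E$. The choice $\eta=0$ and $\zeta\in W$ gives the first claim. The choice $\eta\in E$ and $\zeta=C\eta$ gives the second, using~\eqref{eq:B}. The choice $\eta=e$ and $\zeta=Ce-v$ gives the third.
\end{proof}

\begin{lemma}\label{lem:convex}
Along the orbit of a regular point, the Hilbert--Schmidt norm of $C$ satisfies
\begin{align*}
\frac{d^2}{dt^2}\abs{C}^2\geq2k_0\abs{C}^2.
\end{align*}
\end{lemma}

\begin{proof}
Identify the tangent spaces along the geodesic by parallel transport, so that $v$, $e$, and $E$ are constant. The linearized flow moves a vector $(J,J',\zeta)$ by
\begin{align*}
J''=-R_vJ,\qquad \zeta'=R(v,J)e.
\end{align*}
Taking $J=0$ shows that $W$ and $\Pi$ are constant. Since $T_{\Phi_tp}=d\Phi_t(T_p)$, the maps $A$ and $C$ are smooth in $t$.

For $J\perp v$ let $\beta J$ be the component of $R(v,J)e$ in $E$. Then $\beta e=b$. For $J,w\in E$,
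\begin{align*}
\ip{\beta J,w}=\ip{R(e,w)v,J}=\ip{BJ,w},
\end{align*}
so $\beta|_E=B$. By Lemma~\ref{lem:constraint}, $\beta$ takes values in the image of $R_v-\kappa$, which is orthogonal to $W$. So $\Pi\beta=\beta$.

Differentiating the relation $\Pi\zeta_E=AJ+CJ'$ gives
\begin{align*}
\beta J=(A'-CR_v)J+(A+C')J'.
\end{align*}
At any given time $J$ and $J'$ are arbitrary vectors in $v^\perp$. Hence $A=-C'$ and $C''=-CR_v-\beta$. Substituting the formulas of Lemma~\ref{lem:constraint},
\begin{align}\label{eq:ode}
C''e=-R_v\,Ce,\qquad C''|_E=\big(R_vC-CR_v-\kappa C\big)|_E.
\end{align}
The first equation gives $\ip{C''e,Ce}\geq k_0\abs{Ce}^2$.

For the second, fix a time and an orthonormal basis of $E$ consisting of eigenvectors of $R_v$, with eigenvalues $\kappa_i$. In this basis
\begin{align*}
(C'')_{ij}=(\kappa_i-\kappa_j-\kappa)\,C_{ij},\qquad B_{ij}=(\kappa-\kappa_i)\,C_{ij}.
\end{align*}
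Since $B$ commutes with $R_v$, we have $(\kappa_i-\kappa_j)(\kappa-\kappa_i)C_{ij}=0$. So if $C_{ij}\neq0$, then either $\kappa_i=\kappa_j$ or $\kappa_i=\kappa$. The coefficient $\kappa_i-\kappa_j-\kappa$ then equals $-\kappa$ or $-\kappa_j$, and both are at least $k_0$.

Altogether $\ip{C'',C}\geq k_0\abs C^2$, which implies the lemma.
\end{proof}

The function $\abs C^2$ is measurable and finite $\nu$-almost everywhere. By Poincar\'e recurrence, along almost every orbit it has a finite lower limit both as $t\to+\infty$ and as $t\to-\infty$. A convex function on $\Rb$ with this property is constant. So Lemma~\ref{lem:convex} implies that $C=0$ almost everywhere.

Given an analytic vector field $a$ on $M$, define an analytic vector field on $P$ by
\begin{align*}
V_a(v,e)=\big(0,\ a-\ip{a,v}v,\ -\ip{a,e}v\big).
\end{align*}
By~\eqref{eq:graph}, $V_a(p)\in T_p$ for $\nu$-almost every $p$. So if $f\in\Ic$, then $V_af$ vanishes on $\supp\nu$, that is, $V_af\in\Ic$. Consequently the restriction of $f$ to an integral curve of $V_a$ starting in $Y$ is an analytic function all of whose derivatives vanish at the starting point. So $Y$ is invariant under the flow of $V_a$.

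This flow fixes the base point $x$, moves $v$ along a great circle in the round sphere $S_xM$, and moves $e$ by parallel transport in that sphere. By (b), $Y$ is therefore invariant under parallel transport along every piecewise geodesic path in $S_xM$. Since $n\geq3$, the holonomy group $\SO(n-1)$ of this sphere is transitive on unit tangent vectors at a point. As $\pi(Y)=SM$, we conclude that $Y=P$.

So every $e\perp v$ is an eigenvector of $R_v$. Then at each point the sectional curvature does not depend on the plane, and $g$ has constant curvature by Schur's lemma. \qed

\section{Hyperbolic manifolds}

\begin{proposition}\label{prop:hyp}
Suppose $(M,g)$ has constant curvature $-1$ and $n\geq3$. Then the measure associated to a weak projective metric has no singular part.
\end{proposition}

We will use Ratner's theorem in the following form.

\begin{theorem}\cite{Rat}\label{thm:ratner}
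Suppose $\Gamma$ is a lattice in a connected Lie group $G$ and $H\leq G$ is generated by unipotent one-parameter subgroups. Then every ergodic $H$-invariant probability measure on $\Gamma\backslash G$ is the $L$-invariant measure on a closed orbit of some closed connected subgroup $L\geq H$.
\end{theorem}

After passing to a double cover, the bundle of oriented frames $(v,e_1,\dots,e_{n-1})$ is $\Gamma\backslash G$ with $G=\SO^0(n,1)$. Pull $S$ back to this bundle. Its components $S_{ij}$, $1\leq i,j\leq n-1$, are measures invariant under the frame flow, which we also denote by $\varphi_t$. Let $\wt\mu$ be their trace.

Let $H_k$ be the vector field generating parallel translation in the direction $e_k$, and let $V_k$ generate rotation in the plane of $v$ and $e_k$. Since $Sv=0$, we have $H_kS_{ij}=D_kS_{ij}$ and $V_kS_{ij}=\partial_kS_{ij}$. The fields $U_k^\pm=H_k\pm V_k$ generate unipotent one-parameter subgroups, preserve the Haar measure, and satisfy $d\varphi_t(U_k^\pm)=e^{\pm t}U_k^\pm$. The next lemma is a form of the Hopf argument.

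\begin{lemma}\label{lem:hopf}
If $f\in L^2(\wt\mu)$ is flow invariant and $\psi$ is smooth, then
\begin{align*}
\int f\,U_k^\pm\psi\,dS_{ij}=\int f\,U_i^\pm\psi\,dS_{kj}.
\end{align*}
\end{lemma}

\begin{proof}
For $f=1$ this follows from Proposition~\ref{prop:hamel}(3). Given a smooth function $u$, let
\begin{align*}
u_T=\frac1T\int_0^Tu\circ\varphi_{\mp t}\,dt.
\end{align*}
Then $U_k^\pm u_T=O(1/T)$ uniformly. By the mean ergodic theorem, $u_T$ converges in $L^2(\wt\mu)$ to the projection $\overline u$ of $u$ onto the invariant functions. Apply the case $f=1$ to $\psi u_T$ and let $T\to\infty$. This proves the lemma for $f=\overline u$, and such functions are dense among the invariant ones.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
Suppose the singular part $\wt\mu_s$ of $\wt\mu$ is non-zero. By Lemma~\ref{lem:rankone}, at $\wt\mu_s$-almost every frame we have $\Sigma_{ij}=\varepsilon_i\varepsilon_j$ for a unit vector $\varepsilon\in\Rb^{n-1}$. The line spanned by $\varepsilon$ is flow invariant. Disintegrate over this line:
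\begin{align*}
\wt\mu_s=\int\mu_\varepsilon\,d\lambda(\varepsilon).
\end{align*}
Apply Lemma~\ref{lem:hopf} with $f$ the product of $d\wt\mu_s/d\wt\mu$ and an arbitrary bounded function of the line. Letting $\psi$ range over a countable $C^1$-dense set, we find that
\begin{align*}
\varepsilon_i\,U_k^\pm\mu_\varepsilon=\varepsilon_k\,U_i^\pm\mu_\varepsilon
\end{align*}
for $\lambda$-almost every $\varepsilon$. So $\mu_\varepsilon$ is invariant under the flows of $\sum_kw_kU_k^\pm$ for all $w\perp\varepsilon$. Since $n\geq3$, these generate a copy $H_\varepsilon$ of $\SO^0(n-1,1)$, which is a maximal connected subgroup of $G$. By Theorem~\ref{thm:ratner}, each ergodic component of $\mu_\varepsilon$ is either the Haar measure or is carried by a compact $H_\varepsilon$-orbit.

A compact orbit projects into the unit tangent bundle of a closed immersed totally geodesic hypersurface. There are only countably many such hypersurfaces, since each is determined by a finitely generated subgroup of $\Gamma$. Their unit tangent bundles have codimension two in $SM$ and are tangent to the flow. So by Proposition~\ref{prop:measure}(1) their union is $\mu$-null.

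Hence almost every $\mu_\varepsilon$ is a multiple of the Haar measure. This contradicts the singularity of $\wt\mu_s$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:weak}}

Let $d$ be a weak projective metric with associated measure $\mu$. If $g$ has constant curvature, then after rescaling Proposition~\ref{prop:hyp} gives $\mu_s=0$. Otherwise Theorem~\ref{thm:exceptional} and Proposition~\ref{prop:measure}(1) give $\mu(K)=0$, and then $\mu_s=0$ by Proposition~\ref{prop:measure}(2).

So $\mu$ is absolutely continuous and invariant. By ergodicity $\mu=c(n-1)m$ for some $c\geq0$, and by~\eqref{eq:mu}
\begin{align*}
(\Delta+n-1)(F-c)=0
\end{align*}
on $SM$. On spherical harmonics of degree $k$ this operator is multiplication by $n-1-k(k+n-2)$, which is zero only for $k=1$. Hence
\begin{align*}
F(v)=c\abs v+\alpha(v)
\end{align*}
for some one-form $\alpha$ on $M$ with distributional coefficients. By Proposition~\ref{prop:hamel}(2), $\alpha$ is closed. So its lift to $\wt M$ is $dh$ for some distribution $h$.

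Now~\eqref{eq:F} gives
\begin{align*}
\ell(\exp_x^{-1}y)=c\,d_g(x,y)+h(y)-h(x)
\end{align*}
as distributions on the complement of the diagonal in $\wt M\times\wt M$. The left side is continuous. Integrating in $x$ against a test function with integral one shows that $h$ is continuous off the support of that function. Using two test functions with disjoint supports, we see that $h$ is continuous everywhere. So the identity holds pointwise, and Theorem~\ref{thm:weak} follows.

Finally, a projective metric restricts to a symmetric weak projective metric. Symmetry forces $h$ to be locally constant, and positivity forces $c>0$. So $d=c\,d_g$ near the diagonal. In particular $d$ and $c\,d_g$ assign the same length to every curve, and so they coincide if $d$ is a length metric. This proves Theorem~\ref{thm:main}. \qed

\end{document}
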